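\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Linear growth on del Pezzo surfaces]{Linear growth on del Pezzo surfaces in every positive characteristic}
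\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a del Pezzo surface over a global function field has $O(B^{1+\varepsilon})$ rational points of anti-canonical height at most $B$ away from its rational curves of degree one. This replaces the exponent $1+1/d$ of Glas and Hochfilzer by the conjectured one. The result holds in every degree $d$, in every positive characteristic and for every finite field of constants. For a weak del Pezzo surface we prove that such an estimate holds over all finite extensions of the ground field if and only if the anti-canonical system has a smooth member.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a del Pezzo surface of degree $d=K_X^2$ over a global field $K$ and let $H$ be a height attached to $-K_X$. For an open subset $U\subset X$ put
\[
N_U(B)=\#\{x\in U(K)\colon H(x)\leq B\}.
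\]
The conjectures of Batyrev and Manin \cite{BM} predict that
\begin{equation}\label{eq:linear}
N_U(B)\ll_X B^{1+\varepsilon}
\end{equation}
once $U$ is small enough. A rational curve of anti-canonical degree one can contain $\gg B^2$ points of height at most $B$. We therefore always take $U$ to be the complement of the rational curves $\Gamma\subset X_{\bar K}$ with $-K_X\cdot\Gamma\leq 1$. These are the exceptional curves and, when $d=1$, the singular members of $|-K_X|$.

Surfaces of degree at least $6$ are toric, and the difficulty lies in low degree. Over $\QQ$, Salberger has obtained the exponent $3/\sqrt d+\varepsilon$ in place of $1+\varepsilon$ \cite{Sal23}, and $12/7+\varepsilon$ for cubic surfaces \cite{Sal15}. Heath-Brown \cite{HB} reached $4/3+\varepsilon$ for cubic surfaces under a hypothesis on the ranks of elliptic curves. Glas and Hochfilzer \cite[Theorem 1.2]{GH} extended his method and proved
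\begin{equation}\label{eq:GH}
N_U(B)\ll_X B^{1+1/d+\varepsilon}\qquad(1\leq d\leq 5).
\end{equation}
Their estimate depends on the rank hypothesis over number fields and is unconditional over function fields of characteristic $p>3$. They also proved \eqref{eq:linear} for surfaces of degree $4$ or $5$ with a conic bundle, in characteristic different from $2$.

More has since been learnt over function fields. Let $\FF_q$ be the field of constants. For surfaces over $\FF_q(t)$ that are defined over $\FF_q$, Glas \cite{Glas} obtained the exponent $1+\log C_d/\log q$, where for instance $C_3=27$ and $C_1=6^6$. Tanimoto \cite{Tan} treated non-constant cubic and quartic surfaces, as well as surfaces of other degrees that have a Gorenstein terminal model. He obtains the exponent $1+\varepsilon$ when $p$ is large and $q^\varepsilon$ exceeds a constant depending on $X$. Neither result gives \eqref{eq:linear} for all $\varepsilon$ over a fixed field. Asymptotic formulae are available for certain split surfaces of degree $4$ and $5$; see \cite{DLTT,BFG}. Our first result settles \eqref{eq:linear} in positive characteristic.

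\begin{theorem}\label{th:main}
Let $X$ be a del Pezzo surface of any degree over a global field of any positive characteristic. Then
\[
N_U(B)\ll_X B^{1+\varepsilon}.
\]
\end{theorem}

There is no condition on $q$, and the characteristics $2$ and $3$, which are excluded in \eqref{eq:GH}, are allowed. The exponent $1$ cannot be lowered in general, since a smooth conic in $X$ with a rational point already contributes $\gg B$.

We shall work more generally with \emph{weak} del Pezzo surfaces, for which $-K_X$ is only required to be nef and big. These are the minimal resolutions of the del Pezzo surfaces with Du Val singularities. Here small characteristic is a real obstacle: Beheshti, Lehmann, Riedl and Tanimoto \cite{BLRT} found examples over $\FF_2(t)$ and $\FF_3(t)$ for which no open subset has linear growth. Our second result says exactly when this can happen.

\begin{theorem}\label{th:weak}
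Let $X$ be a weak del Pezzo surface over a global function field $K$.
\begin{enumerate}[(i)]
\item If $|-K_X|$ has a smooth member over $\bar K$, then $U$ is open and dense and $N_U(B)\ll_X B^{1+\varepsilon}$.
\item If it has none, then there is a finite extension of $K$ over which $N_V(B)\gg_V B^{3/2}$ as $B\to\infty$, for every dense open subset $V$.
\end{enumerate}
\end{theorem}

The hypothesis of (i) holds for every del Pezzo surface, and for every weak one with $d\geq3$ or $p\geq5$; see \cite[Section 3]{BLRT} and \cite{KN}. Thus Theorem \ref{th:weak} contains Theorem \ref{th:main}.

Our proof uses the derivation $d/dt$ and the Frobenius map. It gives nothing over number fields, where we do not improve on \eqref{eq:GH}. Moreover, our constants depend on $X$, whereas the bound $B^{2+\varepsilon}$ in \cite{GH} for $d=1$ is uniform.

\subsection{Outline} In Section \ref{sec:tangent} we show that a variety has hardly more points in a box than its tangent spaces do. The simplest case reads as follows.

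\begin{prop}\label{prop:intro}
Let $\mathcal B\subset\FF_q[t]^N$ be the set of vectors of degree at most $h$, and let $F$ be a system of polynomials of degree at most $\Delta$ over $\FF_q(t)$. The number of $x\in\mathcal B$ with $F(x)=0$ and $\#(\mathcal B\cap\ker dF_x)\leq q^m$ is $O_{q,N,\Delta}(q^{m+\varepsilon h})$.
\end{prop}

The proof uses an auxiliary polynomial in $x$ and its derivatives. This was suggested by the ``hidden derivatives'' of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ} in coding theory. The concentration of degrees that we exploit is the one behind Demailly's estimates for jet differentials \cite{Dem11}. Jets were used earlier to count points in characteristic $p$ by Buium and Voloch \cite{BV}.

The tangent space at a point of height $q^h$ on $X$ is a vector bundle of rank $2$ and degree about $h$. Section \ref{sec:tangent} therefore handles the points that are free in the sense of Peyre \cite{Peyre}. The main task is to count the others without any assumption on $p$. It suffices to do this for $d=1$. If there are $q^{eh}$ points with $e>1$, then most of them carry a tangent line of degree at least $eh$. We prolong this line to an arc by means of the Semple tower, as in \cite{Dem97}. A sufficiently long arc forces the point onto a curve of degree one, by a slope argument in the manner of Bogomolov--McQuillan \cite{BMcQ} and Bost \cite{Bost}.

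However, the prolongation stops at length $p$. To continue, we divide by the resulting $p$-closed derivation (compare Ekedahl \cite{Eke}) and count the points afresh on the quotient. The Cartier operator carries the anti-canonical $2$-form down to the quotient, where it shows that there is again only one positive direction. Each such step multiplies the length of the arc by $p$. Lines tangent to the anti-canonical pencil need a separate argument, and it is there that we use the smoothness of its general member.

\subsection{Conventions} From now on $K$ is the function field of a curve $\mathcal C$ with field of constants $\FF_q$ and characteristic $p$. Logarithms are taken to base $q$, and $h$ is a positive integer. Implied constants may depend on $K$ and $\varepsilon$, and on any varieties and rational functions that have been fixed. They never depend on $h$ or on the points being counted. The letter $Q$ denotes a power of $p$, possibly $1$.

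\section{Background}
\subsection{Geometry} Let $X$ be a weak del Pezzo surface of degree $d$ and write $A=-K_X$. The following facts may be found in \cite{Demazure}. We have $h^0(X,mA)=1+dm(m+1)/2$ for $m\geq 0$. The system $|3A|$ contracts the $(-2)$-curves and embeds the resulting normal surface, called the anti-canonical model. For $d\geq3$ the same is true of $|A|$. For $d=2$ the system $|A|$ makes this model a double cover of $\PP^2$, and for $d=1$ it is a pencil with one base point. If $d\geq2$, then blowing up a point outside the $(-2)$-curves gives a weak del Pezzo surface of degree $d-1$.

By adjunction and the Hodge index theorem, an integral curve $\Gamma\subset X_{\bar K}$ with $A\cdot\Gamma\leq1$ is a $(-2)$-curve, a $(-1)$-curve or, when $d=1$, a member of $|A|$. Hence $U$ is open and dense if $|A|$ has a smooth member.

\begin{lemma}\label{lem:closed}
A fixed proper closed subset of $X$ contains $O(B)$ points of $U(K)$ of height at most $B$.
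\end{lemma}
\begin{proof}
It is enough to consider a geometrically integral curve $\Gamma$ that meets $U$. If $A\cdot\Gamma\geq2$, then $|3A|$ maps $\Gamma$ birationally onto a curve of degree $n\geq6$. Such a curve has $O(B^{6/n})$ points of height $O(B^3)$ by \cite[Theorem 1.8]{PS}. Otherwise $\Gamma$ is smooth of genus one, and the Mordell--Weil theorem gives the bound $(\log B)^{O(1)}$.
\end{proof}

\begin{lemma}\label{lem:hilbert}
There is a constant $C_0$ such that for every integral curve $\Gamma\subset X_{\bar K}$ with $A\cdot\Gamma\leq3$ and every $m\geq1$, restriction of $H^0(X_{\bar K},mA)$ to $\Gamma$ has rank at least $m(A\cdot\Gamma)-C_0$.
\end{lemma}
\begin{proof}
The rank is $h^0(mA)-h^0(mA-\Gamma)$. Since $\Gamma^2\geq-2$, the Hodge index theorem leaves finitely many classes for $\Gamma$. For each of them the higher cohomology of $mA$ and $mA-\Gamma$ has bounded dimension, because $A$ is the pullback of an ample class under a birational morphism. Now apply Riemann--Roch.
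\end{proof}

\subsection{Algebraic number theory} For a place $\nu$ of $K$ and $a\in K$ put $|a|_\nu=q^{-\nu(a)\deg\nu}$ and $|a|^+_\nu=\max\{1,|a|_\nu\}$. The logarithmic height is $\hgt(a)=\sum_\nu\log|a|_\nu^+$. The height of a point of an affine variety is the largest height of a coordinate, in some fixed embedding. For a fixed rational function $f$ we have $\hgt(f(z))\ll\hgt(z)+1$ wherever $f$ is regular. We write $\LL(\fb)$ for the Riemann--Roch space of a divisor $\fb$.

We regard a vector bundle on $\mathcal C$ as a $K$-vector space $E$ with a norm $\|\cdot\|_\nu$ at each place. Subspaces and quotients receive the induced norms, so that degrees add in exact sequences. Enlarging the norms does not raise the degree. The line through a vector $\tau\neq0$ has degree
\[
\deg\tau=-\sum_\nu\log\|\tau\|_\nu .
\]
The vectors with $\|\tau\|_\nu\leq1$ for all $\nu$ form an $\FF_q$-space of dimension $h^0(E)$. Their $K$-span $E^+$ satisfies
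\begin{equation}\label{eq:span}
\deg E^+\geq h^0(E)-\dim E.
\end{equation}
If the forms $\eta$ in a basis of the dual of $E$ satisfy $|\eta(\tau)|_\nu\leq c_\nu\|\tau\|_\nu$, then the product formula, applied to a non-zero minor, gives
\begin{equation}\label{eq:slope}
\deg E'\leq\dim E'\sum_\nu\log c_\nu\qquad\text{for every subspace }E'\subset E.
\end{equation}

\subsection{Heights of tangent vectors}
\begin{definition}
A \emph{frame} on a smooth affine $K$-variety $Y$ is a finite set $\Phi\subset K(Y)^\times$ that is closed under inversion and contains generators of $K[Y]$. For $z\in Y(K)$, let $\Phi_z$ be the set of $f\in\Phi$ that are regular at $z$. We give the tangent space $T_z=T_zY$ the norms
\[
\|\tau\|_\nu=\max\{|\tau f|_\nu\colon f\in\Phi_z,\ |f(z)|_\nu\leq1\}.
\]
\end{definition}
Since $\Phi$ is closed under inversion, we have
\begin{equation}\label{eq:spherical}
|\tau f|_\nu\leq(|f(z)|_\nu^+)^2\|\tau\|_\nu\qquad(f\in\Phi_z).
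\end{equation}
In particular, $\deg\tau\leq2\hgt(f(z))$ whenever $\tau f\neq0$.

\begin{lemma}\label{lem:compare}
Let $K'/K$ be finite and purely inseparable. Let $\pi$ be a dominant rational map from $Y_{K'}$ to a projective $K'$-variety $\mathcal Y$, let $\mathcal M$ be a line bundle on $\mathcal Y$ and let $\theta\in H^0(\mathcal Y,\Omega^r\otimes\mathcal M)$. For every frame containing a suitable finite set we have
\[
\deg E\leq\hgt_{\mathcal M}(\pi(z))+O(1)
\]
whenever $\pi$ is defined at $z\in Y(K)$ and $\pi^*\theta$ is non-zero on the $r$-dimensional subspace $E\subset T_z$. If $\mathcal Y$ is fibred over a curve, then the same holds for a relative form $\theta$ and subspaces tangent to the fibres.
\end{lemma}
Here the Weil height $\hgt_{\mathcal M}$ is normalised relative to $K$.
\begin{proof}
Embed $\mathcal Y$ in a projective space so that $\mathcal M$ is trivial on each standard chart. On each chart, $\theta$ is a generator of $\mathcal M$ times a fixed polynomial expression in the affine coordinates and their differentials. For each $\nu$, choose a chart in which the coordinates $f$ satisfy $|f(\pi(z))|_\nu\leq1$. If $K'=K$ and the pullbacks of all the coordinates lie in $\Phi$, then $|\tau f|_\nu\leq\|\tau\|_\nu$. So the norm of $\pi^*\theta$ is bounded at $\nu$ by a constant which is independent of $z$ and is $1$ for almost all $\nu$. The product formula gives the result.

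In general $K'=K(t^{1/Q})$ for a separating element $t$. Write $f=\sum_{i<Q}t^{i/Q}f_i$ and put the non-zero $f_i\in K(Y)$ in $\Phi$. The norms $|\sum t^{i/Q}a_i|_\nu$ and $\max|a_i|_\nu$ on $Q$-tuples over $K_\nu$ are equivalent for all $\nu$ and equal for almost all $\nu$. By \eqref{eq:spherical} the same argument applies.
\end{proof}

\section{Tangent spaces and rational points}\label{sec:tangent}
In Propositions \ref{prop:rigid} and \ref{prop:box} the implied constants depend only on $K,N,\Delta,\kappa,Q$ and $\varepsilon$, and not on the coefficients of the equations.

\subsection{Points without short tangent vectors}
\begin{prop}\label{prop:rigid}
Let $\kappa>0$ and $0\leq h_1,\dots,h_N\leq h$. Let $S$ be a set of $x\in\FF_q[t]^N$ with $\deg x_i\leq h_i$, and let $T_x$ be the common kernel of the differentials at $x$ of the polynomials of degree at most $\Delta$ that vanish on $S$. Suppose that
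\[
n(\tau):=\max_i(\deg\tau_i-h_i)\geq\kappa h
\]
for all $x\in S$ and all non-zero $\tau\in T_x\cap\FF_q[t]^N$. Then $\#S\ll q^{\varepsilon h}$.
\end{prop}
\begin{proof}
By Cramer's rule, the polynomials in question have a basis consisting of $F\in\FF_q[t,X]$ with $\deg_tF+h\deg_XF\leq\Delta_1h$, where $\Delta_1\geq 1$ is an integer depending on $N$ and $\Delta$. Divide $S$ into $O(1)$ parts and renumber the variables. We may then assume that $T_x$ is cut out by the differentials of $c\geq1$ basis elements $F_1,\dots,F_c$, and that $J=\det(\partial F_k/\partial X_i)_{k,i\leq c}$ does not vanish on $S$.

Take a large number $\sigma_0$ and then an integer $\Lambda$ with
\begin{equation}\label{eq:Lambda}
\Lambda^2>4\exp(N\Delta_1(\sigma_0+1)).
\end{equation}
Choose $R$ such that $\sigma=\sum_{0\leq j<R}(1+\Lambda j)^{-1}$ lies in $[\sigma_0,\sigma_0+1]$. Finally choose $M\geq R$ such that $m_j=M/(1+\Lambda j)\geq\sqrt\sigma$ for all $j<R$. We work in the ring
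\[
\mathcal R=\FF_q[t,X_{ij}\colon 1\leq i\leq N,\ 0\leq j<R],\qquad \wt(t)=1,\quad\wt(X_{ij})=h(1+\Lambda j).
\]
For $x\in S$, define $\hat x=(x_{ij})$ by $x_i(t+s)=\sum_jx_{ij}s^j$, so that $\deg x_{ij}\leq h_i$. For $j<R$, let $F_{kj}\in\mathcal R$ be the coefficient of $s^j$ in $F_k(t+s,(\sum_lX_{il}s^l)_i)$. It vanishes at $\hat x$ and has weight at most $h(\Delta_1+\Lambda j)$.

\smallskip
\textbf{Step 1: Typical monomials.} Put $z=\exp(-1/(Mh))$ and pick a monomial $t^{\beta_0}X^\beta$ with probability proportional to $z^{\wt}$. Its exponents are independent geometric variables. The mean of $\beta_0$ is at most $Mh$. The mean of $\beta_{ij}$ lies in $[m_j-1,m_j]$ and its variance is at most $m_j^2$. Call the monomial \emph{typical} if
\begin{enumerate}[(a)]
\item $\beta_0\leq10Mh$;
\item $|\sum_{j<l}(\beta_{ij}-\mathbb E\beta_{ij})|\leq6NM$ for all $i$ and all $l\leq R$;
\item $\sum_{i,j}\max\{0,m_j/\sqrt\sigma-\beta_{ij}\}\leq20NM$.
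\end{enumerate}
Each condition fails with probability at most $1/10$. For (a) this is Markov's inequality. For (b) it is Kolmogorov's, as $\sum m_j^2\leq3M^2$. For (c), the event $\beta_{ij}<m_j/\sqrt\sigma$ has probability at most $2/\sqrt\sigma$, so that the sum has mean at most $2NM$. Hence a monomial is typical with probability at least $1/2$.

Order the factors of a typical $X^\beta$, counted with multiplicity, by putting $X_{ij}\prec X_{i'j'}$ if $i<i'$ and $j<j'$. In an antichain, the values of $j$ belonging to the different $i$ lie in intervals that overlap only at their endpoints. By (b), an antichain therefore has at most
\[
k_0=M(\sigma+13N^2)
\]
elements. By Dilworth's theorem, $X^\beta$ is a product of at most $k_0$ chains. Each chain is the main diagonal of a minor of the matrix $(X_{ij})$. Let $P_\beta$ be the product of these minors. All its monomials have the same row and column degrees as $X^\beta$, and so the same weight. Order the variables first by $j$ and then by $i$, and the monomials lexicographically, starting from the largest variable. Then $X^\beta$ is the leading monomial of $P_\beta$.

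\smallskip
\textbf{Step 2: The auxiliary polynomial.} Regard $J$ as a polynomial in $t$ and the $X_{i0}$. The Jacobian matrix of the $F_{kj}$ with respect to the $X_{ij}$ with $i\leq c$ is block triangular with determinant $J^R$. So the $F_{kj}$ form part of an \'etale coordinate system on $\Spec\mathcal R[1/J]$, and in particular a regular sequence. Let $I$ be the ideal they generate in $\mathcal R[1/J]$.

Let $\mathcal R_w$ be the space of polynomials of weight at most $w$, and put $\mathcal H=\sum_wz^w\dim\mathcal R_w$. Dividing by a non-zero-divisor of weight at most $a$ multiplies such a series by at most $1-z^a$. Consequently
\[
\sum_wz^w\dim\mathcal R_w/(I\cap\mathcal R_w)\leq\mathcal H\prod_{j<R}(1-z^{h(\Delta_1+\Lambda j)})^c.
\]
Put $\mu=c(\sigma-3)M$. We ask that the Hasse derivatives $\partial^\gamma P$ of $P\in\mathcal R_w$ lie in $I$ whenever $|\gamma|<\mu$ and $\gamma$ involves only the $X_{ij}$ with $i\leq c$. Since the Jacobian matrix is invertible, this implies that $P\in I^{\lceil\mu\rceil}$. Let $a_w$ be the number of independent $\FF_q$-linear conditions so imposed. As $\partial^\gamma$ lowers weights by $\wt(X^\gamma)$, we get
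\[
\sum_wa_wz^w\leq\mathcal H\prod_{j<R}\bigg(\frac{1-z^{h(\Delta_1+\Lambda j)}}{1-z^{h(1+\Lambda j)}}\bigg)^c\ \Pr\Big(\sum_{i\leq c}\sum_j\beta_{ij}<\mu\Big).
\]
Each fraction is at most $(\Delta_1+\Lambda j)/(1+\Lambda j)$, so the product is at most $\exp(N\Delta_1\sigma)$. The sum of the $\beta_{ij}$ with $i\leq c$ and $j\geq1$ has mean at least $c(\sigma-2)M$ and variance at most $2cM^2/\Lambda^2$. By Chebyshev's inequality the probability is at most $2/\Lambda^2$. Thus $\sum a_wz^w<\mathcal H/2$ by \eqref{eq:Lambda}.

It follows that for some $w$ there are more than $a_w$ typical monomials of weight at most $w$. Hence $I^{\lceil\mu\rceil}$ contains a non-zero $\FF_q$-linear combination $P$ of polynomials $t^{\beta_0}P_\beta$ with $t^{\beta_0}X^\beta$ typical.

\smallskip
\textbf{Step 3: The order of $P$ at $\hat x$.} Fix $x\in S$. Choose a basis $v_1,\dots,v_N$ of $\FF_q[t]^N$ such that $v_{c+1},\dots,v_N$ is a reduced basis of $T_x\cap\FF_q[t]^N$ for the norm $q^{n(\cdot)}$, and $v_1,\dots,v_c$ give a reduced basis of the quotient lattice. For $i\leq c$, let $v_i^*$ be a shortest vector in $v_i+T_x\otimes\FF_q((1/t))$. For $i>c$, put $v_i^*=v_i$. The $v_i^*$ are orthogonal, and the numbers $n_i=n(v_i^*)$ satisfy
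\begin{equation}\label{eq:ni}
\sum_in_i=-\sum_ih_i,\qquad n_i\geq\kappa h\quad(i>c),\qquad n_i\geq-\Delta_1h\quad(i\leq c).
\end{equation}
The last inequality holds because $dF_k(v_i^*)=dF_k(v_i)$ is a non-zero polynomial for some $k$.

Substitute $(X_{lj})_l=(x_{lj})_l+\sum_iY_{ij}v_i$ for each $j$, and write $P=\sum p_\gamma Y^\gamma$ with $p_\gamma\in\FF_q[t]$. Put $\gamma_i=\sum_j\gamma_{ij}$. Among the $\gamma$ with $p_\gamma\neq0$, first minimise $|\gamma|$, then maximise $\sum j\gamma_{ij}$, and then minimise $\gamma_1+\dots+\gamma_c$. We make three observations about such a $\gamma$.

First, $\gamma_i\leq k_0$ for all $i$. Indeed, the variables $Y_{ij}$ with $i$ fixed alter the matrix $(X_{lj})$ by a matrix of rank one, so every minor has degree at most $1$ in them.

Secondly, $\gamma_1+\dots+\gamma_c\geq\mu$. The lowest homogeneous part of $P$ lies in the $\lceil\mu\rceil$th power of the ideal generated by the linear parts of the $F_{kj}$. That ideal has generators $Y_{ij}+L_{ij}$ for $i\leq c$ and $j<R$, where the linear form $L_{ij}$ involves only variables with second index less than $j$. So the terms of the lowest part with maximal $\sum j\gamma_{ij}$ have degree at least $\mu$ in the $Y_{ij}$ with $i\leq c$.

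Thirdly, $p_\gamma$ is unchanged when the $v_i$ are replaced by the $v_i^*$. This replacement only adds to each $Y_{ij}$ with $i>c$ a combination of $Y_{1j},\dots,Y_{cj}$.

Estimating $p_\gamma$ in the basis $v_i^*$ and using (a), we find that
\[
0\leq\deg p_\gamma\leq10Mh+k_0\sum_ih_i+\sum_i\gamma_in_i=10Mh-\sum_i(k_0-\gamma_i)n_i.
\]
The numbers $k_0-\gamma_i$ are non-negative, and those with $i\leq c$ have sum at most $N(13N^2+3)M$. By \eqref{eq:ni} we conclude that
\begin{equation}\label{eq:order}
\ord_{\hat x}P=|\gamma|\geq Nk_0-C_1M,
\end{equation}
where $C_1$ depends only on $N$, $\Delta$ and $\kappa$.

\smallskip
\textbf{Step 4: Counting.} Over an algebraic closure of $\FF_q(t)$, the points at which $P$ has order at least $Nk_0-C_1M$ form $O(1)$ irreducible varieties of degree $O(1)$. Let $W$ be one of them and let $\xi$ be its generic point. Let $\mathcal I$ be the set of $(i,j)$ for which $\xi_{ij}$ is transcendental over the field generated by the smaller coordinates. The leading monomial $X^\beta$ of $P$ satisfies (b) and (c), and we claim that
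\[
\ord_\xi P\leq\sum_{(i,j)\notin\mathcal I}\beta_{ij}.
\]
Let $P_0$ be the leading coefficient of $P$ in the largest variable $X_{ij}$. Take a Hasse derivative in the other variables, of order $\ord_\xi P_0$, which makes $P_0$ non-zero at $\xi$. Apply it to $P$ and specialise the other variables at $\xi$. The result is a polynomial of degree $\beta_{ij}$ in $X_{ij}$. It has order at most $\beta_{ij}$ at $\xi_{ij}$, and order $0$ if $(i,j)\in\mathcal I$. The claim follows by induction on the number of variables.

Since $|\beta|\leq Nk_0$, we obtain $\sum_{\mathcal I}\beta_{ij}\leq C_1M$. Then (c) gives
\[
\sum_{(i,j)\in\mathcal I}m_j\leq(C_1+20N)M\sqrt\sigma.
\]
Let $d_r$ be the number of $(i,j)\in\mathcal I$ with $j<r$. This is the dimension of the projection of $W$ to the coordinates with $j<r$. Suppose that $d_r\geq\varepsilon r$ for every power $r\leq R$ of $p$. Then $d_r\geq\varepsilon r/p$ for all $r\leq R$, and partial summation gives $\sum_{\mathcal I}m_j\geq\varepsilon M\sigma/p$. This is impossible if we choose $\sigma_0>(p(C_1+20N)/\varepsilon)^2$.

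So $d_r<\varepsilon r$ for some power $r\leq R$ of $p$. Write $x_i=\sum_{l<r}t^ly_{il}$ with $y_{il}\in\FF_q[t^r]$. For $j<r$ we have $x_{ij}=\sum_l\binom ljt^{l-j}y_{il}$, which is an invertible linear change of variables. Thus $\hat x\in W$ confines $(y_{il})$ to a variety of dimension $d_r$ and degree $O(1)$. Each $y_{il}$ takes at most $q^{h/r+1}$ values. Slicing by coordinate hyperplanes, we see that there are $O(q^{d_r(h/r+1)})=O(q^{\varepsilon h})$ such $x$. In view of \eqref{eq:order}, this completes the proof.
\end{proof}

\subsection{The general case} Given divisors $\fb_1,\dots,\fb_N$ of degree at most $h$, we give $K^N$ the norms of the bundle $\bigoplus\OO(\fb_i)$. The saving by the factor $Q$ in the next result is what will allow us to pass to inseparable quotients.

\begin{prop}\label{prop:box}
Let $S\subset\prod\LL(\fb_i)$ be a set of zeros of a system $F$ of polynomials over $K$ of degree at most $\Delta$, and put $T_x=\ker dF_x$. Let $\mathcal I\subset\{1,\dots,N\}$. Suppose that for all $x\in S$:
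\begin{enumerate}[(i)]
\item $h^0(T_x)\leq m$;
\item $x_i$ is a $Q$th power in $K$ for $i\in\mathcal I$;
\item every non-zero $\tau\in T_x$ with $\tau_i=0$ for all $i\in\mathcal I$ has $\deg\tau\leq0$.
\end{enumerate}
Then $\#S\ll q^{m/Q+\varepsilon h}$.
\end{prop}
When $Q=1$ and $\mathcal I=\{1,\dots,N\}$ the last two conditions are empty, and we recover Proposition \ref{prop:intro}.
\begin{proof}
We may assume that $h$ is large and that $m\leq N(h+1)$. Put $n=\lfloor\varepsilon h/(2Q)\rfloor$ and fix $\lfloor h/n\rfloor+1=O(1)$ places of degree $n$.

Suppose that for at least half of the $x\in S$ there is a $\tau\in T_x$ with $\deg\tau>\varepsilon h$. Then $\tau_i\neq0$ for some $i\in\mathcal I$. Define a divisor $\fa$ of degree $\deg\tau$ by $\|\tau\|_\nu=q^{-\nu(\fa)\deg\nu}$. The divisor $(\tau_i)+\fb_i-\fa$ is effective of degree at most $h$, so it avoids one of the fixed places, say $\fp$. We keep a positive proportion of $S$ on which $i$ and $\fp$ are constant. The map
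\[
\LL(\fa)\tau\longrightarrow\LL(\fb_i)/\LL(\fb_i-Q\fp)
\]
given by the $i$th coordinate has kernel $\LL(\fa-Q\fp)\tau$. By Riemann--Roch it has rank $Qn$. So replacing $\fb_i$ by $\fb_i-Q\fp$ lowers $h^0(T_x)$ by at least $Qn$. On the other hand, the $Q$th powers in $\LL(\fb_i)$ lie in at most $q^n$ classes modulo $\LL(\fb_i-Q\fp)$, as one sees from their expansions at $\fp$. Keep the most popular class of $x_i$ and translate by one of its points. We obtain a set of size $\gg q^{-n}\#S$ that satisfies the hypotheses for the new divisors, with $m-Qn$ in place of $m$.

This can be repeated at most $m/(Qn)=O(1)$ times. We arrive at a set of size $\gg q^{-m/Q}\#S$ all of whose tangent vectors have degree at most $\varepsilon h$. In the same way, subtract a place of degree $\lceil2\varepsilon h\rceil$ from every $\fb_i$. This costs a factor $O(q^{2N\varepsilon h})$, and now all tangent vectors have degree at most $-\varepsilon h$.

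Finally, restrict scalars along a fixed map $t\colon\mathcal C\to\PP^1$. The direct image of $\bigoplus\OO(\fb_i)$ is a sum of line bundles $\OO(h_l)$ with $h_l\leq h$. Coordinates with $h_l<0$ vanish on our set and may be omitted. A non-zero polynomial tangent vector $\tau$ has degree at least $-n(\tau)\deg t$ over $K$. So Proposition \ref{prop:rigid} applies with $\kappa=\varepsilon/\deg t$, and the result follows on redefining $\varepsilon$.
\end{proof}

\begin{corollary}\label{cor:count}
Let $\Phi$ be a frame on $Y$ and let $C\geq1$. The number of $z\in Y(K)$ with $\hgt(z)\leq Ch$ and $h^0(T_z)\leq m$ is $O(q^{m+\varepsilon h})$. Let $s\in\Phi\cap K[Y]$. If we also require that $s(z)$ be a $Q$th power and that every non-zero $\tau\in T_z$ with $\tau s=0$ have $\deg\tau\leq0$, then the number is $O(q^{m/Q+\varepsilon h})$.
\end{corollary}
\begin{proof}
We may assume that $\Phi_z$ is independent of $z$. Fix a divisor in each divisor class. For $f\in\Phi_z$, write $f(z)=a_f/b_f$, where $a_f,b_f\in\LL(\fb_f)$ generate $\OO(\fb_f)$ and $\fb_f$ is one of the fixed divisors. For the second assertion, obtain $a_s,b_s,\fb_s$ by applying this to $s(z)^{1/Q}$ and taking $Q$th powers. There are $O(h^{\#\Phi})$ possibilities for the divisors $\fb_f$, and we fix one.

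Let $Y'$ be the open set on which all $f\in\Phi_z$ are regular. The point $(a_f,b_f)_f$ lies on a fixed locally closed subvariety of affine space, isomorphic to $Y'\times\mathbb G_m^{\Phi_z}$. Its tangent space maps to $T_z$ by $\tau f=(b_f\dot a_f-a_f\dot b_f)/b_f^2$. This map does not increase norms, and its kernel is a trivial bundle. So the new tangent space has $h^0\leq m+\#\Phi$. Under the additional requirements, its non-zero vectors with $\dot a_s=\dot b_s=0$ have degree at most $0$. Now apply Proposition \ref{prop:box}.
\end{proof}

\section{Derivations and inseparable quotients}\label{sec:der}
\subsection{Local parameters}\label{sec:param} Let $D$ be a $K$-derivation of a $K$-algebra that is a domain, let $s$ be an element with $Ds=1$, and let $z$ be a $K$-point with local ring $\OO$. Let $\Phi_0\ni s$ be a finite set of non-zero elements of the fraction field, closed under inversion. Define
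\begin{equation}\label{eq:Phik}
\Phi_{k+1}=\Phi_k\cup\{Df/Dg\colon f,g\in\Phi_k,\ Df\neq0,\ Dg\neq0\}
\end{equation}
and
\[
m_{k,\nu}=\max\{|Df(z)|_\nu\colon f\in\Phi_k\cap\OO,\ |f(z)|_\nu\leq1\},\qquad b_k=-\sum_\nu\log m_{k,\nu}.
\]
Thus $b_k$ is the degree of the tangent vector $D$ with respect to $\Phi_k$, and
\begin{equation}\label{eq:bk}
2\hgt(s(z))\geq b_0\geq b_1\geq\cdots.
\end{equation}
Now fix $k$. At each place $\nu$, choose a function $g=g_\nu$ at which the maximum $m_{k,\nu}$ is attained, and put
\[
\partial=(Dg)^{-1}D,\qquad\lambda_\nu=m_{k+p,\nu}/m_{k,\nu}\geq1.
\]
Then $\partial$ is a derivation of $\OO$, and $\sum_\nu\log\lambda_\nu=b_k-b_{k+p}$.

\begin{lemma}\label{lem:param}
For $f\in\Phi_k\cap\OO$ and $0\leq j\leq p$ we have $|\partial^jf(z)|_\nu\leq(\lambda_\nu|f(z)|_\nu^+)^{2^p}$.
\end{lemma}
\begin{proof}
The function $\partial^jf$ is zero or lies in $\Phi_{k+j}$. So \eqref{eq:spherical} gives $|\partial^{j+1}f(z)|^+_\nu\leq\lambda_\nu(|\partial^jf(z)|_\nu^+)^2$ for $j<p$. Multiply by $\lambda_\nu$ and iterate.
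\end{proof}

\subsection{Quotients}\label{sec:quot} Suppose now that the algebra is $K[Z]$ for a smooth affine variety $Z$, that $\Phi_0$ is a frame and that $D^p=0$. Let $Z^+$ be the spectrum of the kernel of $D$. Write $z^+$ for the image of $z$, $\OO^+$ for its local ring, and $s^+$ for $s^p$ regarded as a function on $Z^+$. Taylor's formula gives
\[
K[Z]=K[Z^+][s]/(s^p-s^+).
\]
So $Z\to Z^+$ is finite, flat and purely inseparable, and $Z^+$ is smooth. Furthermore
\begin{equation}\label{eq:Omega}
\Omega_Z=\OO_Z\,ds\ \oplus\ \OO_Z\otimes(\Omega_{Z^+}/ds^+).
\end{equation}
Hence the map $T_zZ\to T_{z^+}Z^+$ has kernel $KD$ and image $T^0=\ker ds^+$.

Since $Dg(z)\neq0$, the powers $1,g,\dots,g^{p-1}$ also form a basis of $\OO$ over $\OO^+$. Explicitly,
\begin{equation}\label{eq:expand}
f=\sum_{i<p}F_ig^i,\qquad F_i=\sum_{l<p-i}\frac{(-g)^l}{i!\,l!}\,\partial^{i+l}f.
\end{equation}
For $f\in\Phi_k\cap\OO$, Lemma \ref{lem:param} yields
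\begin{equation}\label{eq:Fi}
|F_i(z^+)|^+_\nu\leq(\lambda_\nu|f(z)|^+_\nu)^{2^p}.
\end{equation}
Expanding $g$ in powers of $s$, we also see that
\begin{equation}\label{eq:dgp}
d(g^p)=(Dg)^p\,ds^+\qquad\text{on }Z^+.
\end{equation}
We use the frame $\Phi_k$ on $Z$. On $Z^+$ we use any frame $\Phi^+$ which contains $f^p$ and the non-zero $F_i$ for all $f,g\in\Phi_k$ with $Dg\neq0$. This condition does not involve $z$ or $\nu$.

\begin{lemma}\label{lem:quot}
We have $\deg(T_{z^+}/T^0)\leq pb_k$. If $Z$ is a surface, then also
\[
\deg T^0\leq\deg(T_z/KD)+2^{p+1}(b_k-b_{k+p}).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:dgp} we have $\|\tau\|_\nu\geq|\tau(g^p)|_\nu=m_{k,\nu}^p|\tau s^+|_\nu$, which proves the first claim. If $\tau\in T^0$, then $\tau(g^p)=0$. Hence $f\mapsto\sum\tau(F_i)g(z)^i$ is a tangent vector at $z$ that maps to $\tau$. By \eqref{eq:spherical} and \eqref{eq:Fi}, its norm at $\nu$ is at most $\lambda_\nu^{2^{p+1}}\|\tau\|_\nu$. This proves the second claim.
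\end{proof}

\subsection{Bounded forms}
\begin{definition}
Fix a frame $\Phi$, a point $z$ and a place $\nu$. A function or differential form is \emph{$(\rho,n)$-bounded} if it is a sum of terms
\[
cf_1\cdots f_l\,df_{l+1}\wedge\dots\wedge df_r
\]
with $r\leq n$, $c\in K$, $f_i\in\Phi_z$ and $|c|_\nu^+\prod_{i\leq r}|f_i(z)|_\nu^+\leq\rho$.
\end{definition}
A $(\rho,n)$-bounded function has absolute value at most $\rho$ at $z$. By \eqref{eq:spherical}, a $(\rho,n)$-bounded $1$-form $\zeta$ satisfies $|\zeta(\tau)|_\nu\leq\rho^2\|\tau\|_\nu$.

\begin{lemma}\label{lem:cartier}
In the setting of Section \ref{sec:quot}, put $\rho'=(\rho\lambda_\nu^n)^{2^p}$.
\begin{enumerate}[(i)]
\item If $f\in\OO$ is $(\rho,n)$-bounded, then $f^p$ and the coefficients of $f$ in the basis $(g-g(z))^i$, $i<p$, are $(\rho',2n)$-bounded on $Z^+$.
\item Let $\eta\equiv\sum_{i<p}s^i\eta_i$ modulo $ds$, where the $\eta_i$ are $1$-forms on $Z^+$ regular at $z^+$. If $ds\wedge\eta$ is $(\rho,n)$-bounded, then $\eta_{p-1}\equiv(Dg)^p\zeta$ modulo $ds^+$ for a $(\rho',2n)$-bounded $1$-form $\zeta$ on $Z^+$.
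\end{enumerate}
\end{lemma}
\begin{proof}
The assertion about $f^p$ is clear. For the rest of (i), expand each factor of each term by \eqref{eq:expand} and multiply out. Every factor contributes one $F_i$, which is controlled by \eqref{eq:Fi}. Reducing the powers of $g$ introduces at most $n$ factors $g^p\in\Phi^+$. As $|g(z)|_\nu\leq1$, neither these nor the shift by $g(z)$ affect the bound.

For (ii), write $[a]_g$ for the coefficient of $g^{p-1}$ in $a\in\OO$, and similarly for $s$. The independence of the Cartier operator from the parameter, in the form proved by Tate \cite{Tate}, states that
\[
[a]_s=(Dg)^p\,[a/Dg]_g.
\]
This extends by linearity to the second summand of \eqref{eq:Omega}. Take $a=\sum s^i\eta_i$, which is the contraction of $ds\wedge\eta$ with $D$. Then $[a]_s=\eta_{p-1}$, and $a/Dg$ is the contraction of $ds\wedge\eta$ with $\partial$. Now the contraction of $df\wedge df'$ with $\partial$ is
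\[
\sum_{i,j}i\,g^{i+j-1}(F_i\,dF'_j-F'_i\,dF_j).
\]
Multiplying out as in (i), we see that $[a/Dg]_g$ is represented by a $(\rho',2n)$-bounded form $\zeta$.
\end{proof}

\section{del Pezzo surfaces of degree 1}\label{sec:dp1}
In this section we prove Theorem \ref{th:weak}(i) for $d=1$. Let $\sigma_0,\sigma_1$ be a basis of $H^0(X,A)$ and put $u=\sigma_1/\sigma_0$. Blowing up the base point gives a fibration $u\colon\widetilde X\to\PP^1$, whose generic fibre is an elliptic curve $\mathcal E$ over $K(u)$. Choose $\xi\in K(X)$ and a dense affine open set $X^\circ\subset U$ on which $\sigma_0\neq0$ and $(u,\xi)$ are \'etale coordinates. For $x\in X^\circ(K)$ we have $\hgt(u(x))\leq\log H(x)+O(1)$.

\subsection{The positive line} Suppose that the theorem fails. Then there is an $e>1$ and a sequence of sets $S_h\subset\{x\in U(K)\colon H(x)\leq q^h\}$ with
\[
\limsup_{h\to\infty}h^{-1}\log\#S_h>e.
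\]
We fix $e$ and call any such sequence a \emph{large family}. To \emph{shrink} it means to pass to a large subfamily, and we shall do so finitely many times. If a large family is divided into finitely many parts, then one of them is large. In particular we may discard finitely many $h$, and by Lemma \ref{lem:closed} we may discard the points of any fixed proper closed subset. So we can assume that $S_h\subset X^\circ(K)$.

Let $\Phi$ be a frame on a smooth affine variety $Y$ and let $0<\delta<e-1$. Suppose that for a large family we are given injections $x\mapsto z$ from $S_h$ to $Y(K)$ with $\hgt(z)\ll h$. Consider the following conditions on these points, in which $s\in\Phi\cap K[Y]$.
\begin{enumerate}
\item[(A1)] Every subspace of $T_z$ of dimension at least $2$ has degree at most $(Q+\delta)h$.
\item[(A2)] The value $s(z)$ is a $Q$th power, and every non-zero $\tau\in T_z$ with $\tau s=0$ has $\deg\tau\leq0$.
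\end{enumerate}

\begin{lemma}\label{lem:line}
Assume \emph{(A1)}, and assume \emph{(A2)} if $Q>1$. After shrinking, each $T_z$ contains a line $\ell$ with $\deg\ell\geq Qeh$, and every non-zero subspace of $T_z/\ell$ has degree at most $(Q+\delta)h-\deg\ell<0$.
\end{lemma}
\begin{proof}
By Corollary \ref{cor:count} we may discard the points with $h^0(T_z)\leq Qeh+\dim Y$. For the others, \eqref{eq:span} provides a subspace $\ell$ of degree at least $Qeh>(Q+\delta)h$. By (A1) it is a line. The last assertion is (A1) for the subspaces that contain $\ell$.
\end{proof}

Thus $\ell$ is the only line of non-negative degree, and we call it the \emph{positive line}. Both conditions survive when $\Phi$ is enlarged. By uniqueness, after a further shrinking the same line has degree at least $Qeh$ for the larger frame.

We shall apply Section \ref{sec:param} when $D$ spans the positive line for each of the frames $\Phi_k$ with $k\leq k_1$, and $k_1$ may be taken as large as we wish. By \eqref{eq:bk} the numbers $b_k$ then decrease within an interval $[0,O(h)]$ that does not depend on $k_1$. Given $\delta'>0$, we may therefore shrink the family and find a single $k$ for which
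\begin{equation}\label{eq:stable}
b_k\geq Qeh,\qquad\sum_\nu\log\lambda_\nu=b_k-b_{k+p}\leq\delta'h.
\end{equation}

To begin, take $Y=X^\circ$ and $z=x$. As $\Omega_X^2\otimes\OO(A)$ is trivial, Lemma \ref{lem:compare} gives a frame containing $u$ and $\xi$ for which $\deg T_x\leq h+O(1)$. So (A1) holds with $Q=1$ and any $\delta>0$, once $h$ is large. After shrinking, either $du$ vanishes on the positive line for all $x$, or it does so for none. We shall obtain a contradiction in each case.

\subsection{Lines tangent to the pencil} Suppose that $du$ vanishes on the positive line. We construct surfaces $Y_Q$, starting from $Y_1=X^\circ$, with \'etale coordinates $(u,\xi^Q)$. Let $D$ be the derivation on $Y_Q$ with $Du=0$ and $D(\xi^Q)=1$. Then $D^p=0$, and we put $Y_{pQ}=Y_Q^+$, taking $s=\xi^Q$ in Section \ref{sec:quot}. The function field of $Y_Q$ is that of the Frobenius twist $\mathcal E^{(Q)}$ over $K(u)$. The map $X^\circ\to Y_Q$ is purely inseparable, and we let $z$ be the image of $x$.

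We claim that for every $Q$, after shrinking, there is a frame on $Y_Q$ for which (A1) and (A2) hold with $s=\xi^Q$ and the positive line is $KD$. This is true for $Q=1$. Assume it for $Q$, and choose $k$ as in \eqref{eq:stable} with $\delta'$ small. Lemmas \ref{lem:quot} and \ref{lem:line} give
\[
\deg T^0\leq(Q+\delta-Qe+2^{p+1}\delta')h<0,
\]
which is (A2) for $Y_{pQ}$.

Over a finite purely inseparable extension of $K$, the surface $Y_{pQ}$ is birational to a smooth relatively minimal elliptic surface $\mathcal Y\to\PP^1$ with a section. By the canonical bundle formula \cite{BomMum}, $\Omega^2_{\mathcal Y}$ is the pullback of $\OO(\chi-2)$, where $\chi=\chi(\OO_{\mathcal Y})\geq0$. So $\Omega_{\mathcal Y}^2\otimes u^*\OO(2)$ has a non-zero section. After enlarging the frame and discarding a closed subset, Lemma \ref{lem:compare} gives
\[
\deg T_{z^+}\leq2h+O(1)\leq(pQ+\delta)h.
\]
This is (A1). By Lemma \ref{lem:line} there is a positive line of degree at least $pQeh>2\hgt(u(x))$. We may assume that $u$ lies in the frame, and then $du$ vanishes on this line by \eqref{eq:spherical}. The claim follows.

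A non-zero regular differential on $\mathcal E$, multiplied by a suitable polynomial in $u$, extends to a section $\theta$ of $\Omega^1_{\widetilde X/\PP^1}\otimes u^*\OO(a)$ for some $a\geq0$. Let $Q>a$ be an even power of $p$. Then there is a separable isogeny $\mathcal E^{(Q)}\to\mathcal E$ over $K(u)$. If $\mathcal E$ is ordinary, we take the iterated Verschiebung. If $\mathcal E$ is supersingular, then multiplication by $p$ is purely inseparable and induces an isomorphism $\mathcal E^{(p^2)}\cong\mathcal E$, which we iterate. The isogeny defines a rational map $\pi\colon Y_Q\dashrightarrow\widetilde X$ over $\PP^1$, and $\pi^*\theta$ is non-zero on $KD$ outside a proper closed subset. For a large enough frame, Lemma \ref{lem:compare} now gives
\[
Qeh\leq\deg KD\leq ah+O(1),
\]
which is a contradiction.

\subsection{Lines transverse to the pencil} Suppose from now on that $du$ does not vanish on the positive line. Then (A2) holds on $X^\circ$ with $Q=1$ and $s=u$. With $C_0$ as in Lemma \ref{lem:hilbert}, fix an integer $m_1\geq1$ such that
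\begin{equation}\label{eq:m1}
2m_1-C_0>2m_1/e+3.
\end{equation}
For $m\in\{3,m_1\}$, fix a basis $\Sigma_m$ of $H^0(X,mA)$.

Cover $X$ by charts as in the proof of Lemma \ref{lem:compare}, each with a fixed generator of $\OO(A)$. For each $x$ and $\nu$, choose a chart in which the coordinates of $x$ are integral at $\nu$, and let $\theta_\nu$ be its generator. The sum of $-\log|(\sigma_0/\theta_\nu)(x)|_\nu$ over $\nu$ is a Weil height for $A$. After multiplying $H$ by a constant, we may therefore assume that
\begin{equation}\label{eq:weil}
\sum_\nu\log|(\sigma_0/\theta_\nu)(x)|_\nu\geq-h\qquad(x\in S_h).
\end{equation}

\begin{definition}\label{def:stage}
A \emph{stage of level $Q$ and tolerance $\delta$} consists of the following data.
\begin{itemize}
\item A smooth affine variety $Y$, a frame $\Phi$ containing \'etale coordinates $s,y_1,\dots,y_r$, and $1$-forms $\eta_1,\dots,\eta_r$ that together with $ds$ form a basis of $\Omega_Y$.
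\item A homomorphism of $K[u]$-algebras $K[X^\circ]\to K[Y][u]/(u^Q-s)$, and an integer $n\geq1$.
\item A large family and, for each $x\in S_h$, a point $z\in Y(K)$ with $\hgt(z)\ll h$ and $s(z)=u(x)^Q$. Put $v=u-u(x)$. Evaluation at $z$ gives an \emph{arc} $K[X^\circ]\to K[v]/(v^Q)$, which must be centred at $x$.
\end{itemize}
We require (A1) and (A2). For each $x$ we also require numbers $\rho_\nu\geq1$ with $\sum_\nu\log\rho_\nu\leq\delta h$ that have the two properties below. Here $\OO_z[u]$ stands for $\OO_{Y,z}[u]/(u^Q-s)$, and in sums over places almost all terms are to be zero.
\begin{enumerate}
\item[(B)] There are units $w_\nu\in\OO_{Y,z}$ with $\sum_\nu\log|w_\nu(z)|_\nu\geq-Qh$, such that $w_\nu$, $sw_\nu$ and the forms $w_\nu\,ds\wedge\eta_\alpha$ are $(\rho_\nu,n)$-bounded at $\nu$.
\item[(C)] For $0\leq i<Q$ there are elements $G_{i,\nu}\in\OO_z[u]$ whose images in $K[v]/(v^Q)$ have lowest term $c_{i,\nu}v^i$, where $\sum_\nu\log|c_{i,\nu}|_\nu\leq-ieh$. For $m\in\{3,m_1\}$ and $\sigma\in\Sigma_m$, the image of $\sigma/\theta_\nu^m$ in $\OO_z[u]$ is a combination of the $G_{i,\nu}$ with coefficients in $\OO_{Y,z}$ that are $(\rho_\nu,n)$-bounded at $\nu$.
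\end{enumerate}
\end{definition}

Note that $z$ determines the arc, and hence $x$. There is a stage of level $1$ and any tolerance $\delta>0$. Indeed, take $Y=X^\circ$ and $s=u$, and choose $\eta_1$ so that $du\wedge\eta_1$ has divisor $-\mathrm{div}(\sigma_0)$ on $X$. Put $w_\nu=\sigma_0/\theta_\nu$ and $G_{0,\nu}=1$. The functions and forms in (B) and (C) are then regular on the chosen chart, so they are fixed polynomial expressions in its coordinates. If the frame contains these coordinates, we can take $\sum\log\rho_\nu=O(1)$.

\begin{prop}\label{prop:step}
Put $\delta^+=p2^{p+2}\delta$ and suppose that $\delta^+<e-1$. If there is a stage of level $Q$ and tolerance $\delta$, then there is one of level $pQ$ and tolerance $\delta^+$.
\end{prop}
\begin{proof}
\textbf{Step 1: Prolonging the positive line.} Let $J_k=Y\times\A^{rk}$, with additional coordinates $y_\alpha^{(i)}$ for $1\leq i\leq k$, and write $y^{(0)}_\alpha=y_\alpha$. On $\bigcup_kK[J_k]$ let $D$ be the derivation with $Ds=1$ and $Dy_\alpha^{(i)}=y_\alpha^{(i+1)}$. Starting from $\Phi_0=\Phi$, the rule \eqref{eq:Phik} produces a frame $\Phi_k$ on $J_k$. We construct compatible points $z_k\in J_k(K)$ of height $O_k(h)$, with $z_0=z$, which satisfy (A1) and (A2).

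Given $z_k$, let $\tau$ span the positive line $\ell_k$, which exists after shrinking. By (A2) we have $\tau s\neq0$. Define $z_{k+1}$ by $y_\alpha^{(k+1)}=\tau y_\alpha^{(k)}/\tau s$. Since $\deg\tau\geq0$, these coordinates have height $O_k(h)$ by \eqref{eq:spherical}. For $k\geq1$, the projection to $T_{z_{k-1}}$ does not increase norms and so maps $\ell_k$ onto $\ell_{k-1}$. It follows by induction that $\ell_k$ is spanned by the vector $f\mapsto Df(z_{k+1})$. In particular $\deg\ell_k=b_k$.

Let $\tau=\sum a_\alpha\,\partial/\partial y_\alpha^{(k+1)}$ now be a vector in the kernel of $T_{z_{k+1}}\to T_{z_k}$, and put $\bar\tau=\sum a_\alpha\,\partial/\partial y_\alpha^{(k)}\in T_{z_k}$. For functions $f,g$ on $J_k$ we have $\tau(Df)=\bar\tau f$, and therefore
\[
Dg\cdot\tau\Big(\frac{Df}{Dg}\Big)=\Big(\bar\tau-\frac{\bar\tau g}{Dg}D\Big)f
\]
at $z_{k+1}$. Take for $g$ a function at which $m_{k,\nu}$ is attained. If $f\in\Phi_k$ and $|f(z_k)|_\nu\leq1$, then $Df/Dg$ is zero or lies in $\Phi_{k+1}$, and its value is integral at $\nu$. So the class of $\bar\tau$ in $T_{z_k}/\ell_k$ has norm at most $m_{k,\nu}\|\tau\|_\nu$. The map from $\tau$ to this class is injective. By Lemma \ref{lem:line}, every non-zero subspace of the kernel has degree at most $(Q+\delta)h-2b_k<0$.

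This gives (A2) for $z_{k+1}$. For (A1), let $E$ be a subspace of dimension at least $2$. If it meets the kernel trivially, we apply (A1) to its image. If not, then since its image has degree at most $b_k$, we get $\deg E\leq(Q+\delta)h-b_k$.

\smallskip
\textbf{Step 2: The $p$th derivatives vanish.} Carry out Step 1 far enough to choose $k$ as in \eqref{eq:stable} with $\delta'=\delta$, and give the remaining coordinates arbitrary values. Hochschild's formula states that
\[
\partial^p=(Dg)^{-p}D^p+\partial^{p-1}(1/Dg)\,D.
\]
Restrict these derivations to $\OO_{Y,z}$ and evaluate them at our point, so that they become vectors in $T_z$. By Lemma \ref{lem:param} we have $\|\partial^p\|_\nu\leq\lambda_\nu^{2^p}$. Hence the class of $D^p$ in $T_z/\ell_0$ has norm at most $m_{k,\nu}^p\lambda_\nu^{2^p}$. If it were non-zero, its degree would be at least $pb_k-2^p\delta h>0$, contrary to Lemma \ref{lem:line}. So $D^p\in\ell_0$. As $D^ps=0$, this vector is zero, and so $y_\alpha^{(p)}(z_p)=0$ for all $\alpha$.

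\smallskip
\textbf{Step 3: The new stage.} Put $Z=J_{p-1}$ and write $z$ for $z_{p-1}$. From now on let $D$ be the derivation of $K[Z]$ defined as before, except that $Dy_\alpha^{(p-1)}=0$. Then $D^p=0$, and by Step 2 the vector $D$ spans the positive line at $z$. Apply Section \ref{sec:der} to this derivation, starting from the frame $\Phi_{p-1}$. Choose $k$ as in \eqref{eq:stable} with $\delta'=\delta/n$.

The new stage is carried by $Z^+$, with the frame $\Phi^+$, the function $s^+$ and the points $z^+$. Write
\[
y_\alpha=\sum_{i<p}y_{\alpha i}s^i,\qquad\eta_\alpha\equiv\sum_{i<p}s^i\eta_{\alpha i}\pmod{ds},
\]
with functions $y_{\alpha i}$ and forms $\eta_{\alpha i}$ on $Z^+$. The $y_{\alpha i}$ and the $y_\alpha^{(i)}$ are related by an invertible triangular matrix over $K[s]$. So $s^+$ and the $y_{\alpha i}$ are \'etale coordinates by \eqref{eq:Omega}, and we include them in $\Phi^+$. Each $dy_\alpha$ is a combination of $\eta_1,\dots,\eta_r$ modulo $ds$. Comparing coefficients of powers of $s$, we see that $ds^+$ and the $\eta_{\alpha i}$ form a basis of $\Omega_{Z^+}$. The inclusion $K[Y]\subset K[Z^+][s]/(s^p-s^+)$ gives a homomorphism
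\[
K[Y][u]/(u^Q-s)\longrightarrow K[Z^+][u]/(u^{pQ}-s^+).
\]
The resulting arc of length $pQ$ agrees with the old one modulo $v^Q$. Finally, put
\[
\rho^+_\nu=(\rho_\nu\lambda_\nu^n)^{p2^p},\qquad n^+=2pn+1,\qquad w_\nu^+=w_\nu^p.
\]
Then $2\sum_\nu\log\rho_\nu^+\leq\delta^+h$.

\smallskip
\textbf{Step 4: Verification.} We omit the index $\nu$ from $w_\nu$. For $0\leq i<p$, the form
\[
w^ps^{p-1-i}\,ds\wedge\eta_\alpha=w^i\,(sw)^{p-1-i}\cdot w\,ds\wedge\eta_\alpha
\]
is $(\rho_\nu^p,pn)$-bounded by (B). Lemma \ref{lem:cartier}(ii) gives a $(\rho^+_\nu,2pn)$-bounded form $\zeta$ with
\begin{equation}\label{eq:key}
w^p\eta_{\alpha i}\equiv(Dg)^p\zeta\pmod{ds^+}.
\end{equation}
By \eqref{eq:dgp} we have $w^p\,ds^+\wedge\eta_{\alpha i}=d(g^p)\wedge\zeta$, which is $(\rho_\nu^+,n^+)$-bounded. So are $w^p$ and $s^+w^p=(sw)^p$, by Lemma \ref{lem:cartier}(i). This proves (B).

For $\tau\in T^0=\ker ds^+$, the congruence \eqref{eq:key} gives
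\[
|\eta_{\alpha i}(\tau)|_\nu\leq|w(z)|_\nu^{-p}\,m_{k,\nu}^p\,(\rho_\nu^+)^2\,\|\tau\|_\nu.
\]
By \eqref{eq:slope}, every non-zero subspace of $T^0$ has degree at most
\[
pQh-pb_k+\delta^+h<0.
\]
This proves (A2). A subspace of $T_{z^+}$ of dimension at least $2$ meets $T^0$ non-trivially, and $\deg(T_{z^+}/T^0)\leq pb_k$ by Lemma \ref{lem:quot}. Such a subspace therefore has degree at most $(pQ+\delta^+)h$, which is (A1).

For (C), put $G^+_{i+Ql,\nu}=G_{i,\nu}\,(g-g(z))^l$ for $i<Q$ and $l<p$. On the new arc we have $s-s(z)=v^Q$. So $g-g(z)$ has lowest term $Dg(z)v^Q$, and
\[
\sum_\nu\log|c^+_{i+Ql,\nu}|_\nu\leq-ieh-lb_k\leq-(i+Ql)eh.
\]
The new coefficients are bounded by Lemma \ref{lem:cartier}(i).
\end{proof}

\subsection{Long arcs} Fix a power $Q>9m_1$ of $p$. Starting from a small enough tolerance, Proposition \ref{prop:step} produces a stage of level $Q$ and tolerance $\delta<e-1$. Take a point $x\in S_h$ of its family. For $m\in\{3,m_1\}$, let $R=R_m$ be the rank of the map
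\[
H^0(X,mA)\longrightarrow K[v]/(v^Q)
\]
that restricts $\sigma/\sigma_0^m$ to the arc. Choose $R$ elements of $\Sigma_m$ with independent images. Let $o_1<\dots<o_R$ be the orders of vanishing that occur in the span of these images, and let $\mathcal D\in K^\times$ be the minor formed by their coefficients at $v^{o_1},\dots,v^{o_R}$.

At a place $\nu$, form the corresponding minor for the functions $\sigma/\theta_\nu^m$ in the basis given by the $G_{i,\nu}$. Putting the rows in echelon form shows that it equals
\[
\mathcal D\cdot(\sigma_0/\theta_\nu)(x)^{mR}\prod_{j\leq R}c_{o_j,\nu}^{-1}.
\]
By (C) its absolute value is at most $\rho_\nu^R$. The product formula and \eqref{eq:weil} now give $eh\sum_jo_j\leq(m+\delta)Rh$. Since $\sum_jo_j\geq R(R-1)/2$, we obtain $R_m\leq1+2(m+\delta)/e$. In particular
\begin{equation}\label{eq:ranks}
R_3<7,\qquad R_{m_1}\leq2m_1/e+3.
\end{equation}

As $h^0(X,3A)=7$, some member of $|3A|$ contains the arc. Since $x$ lies on no $(-2)$-curve, at most three geometric components of this member pass through $x$, counted with multiplicity. So one of them, say $\Gamma$, contains the subarc of length $\lceil Q/3\rceil$. Because $Q/3>3m_1\geq m_1(A\cdot\Gamma)$, every section of $m_1A$ that vanishes on the arc vanishes on $\Gamma$. Lemma \ref{lem:hilbert} gives
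\[
R_{m_1}\geq m_1(A\cdot\Gamma)-C_0.
\]
By \eqref{eq:m1} and \eqref{eq:ranks} it follows that $A\cdot\Gamma=1$. Since $x\in U$, the curve $\Gamma$ is not a $(-1)$-curve. It is therefore the member $u=u(x)$ of $|A|$. But its local equation $v$ vanishes only to order $1$ on the arc. This contradiction proves Theorem \ref{th:weak}(i) for $d=1$.

\section{del Pezzo surfaces of degree 2--9}
We deduce Theorem \ref{th:weak}(i) by induction on $d$. Let $d\geq2$. If $X(K)$ is not Zariski dense, then Lemma \ref{lem:closed} suffices. Otherwise we can choose a point of $U(K)$ that lies on a smooth member of $|A|$, because the smooth members cover a dense open set. Let $X'$ be the blow-up of this point. It is a weak del Pezzo surface of degree $d-1$, and the strict transform of the chosen member is a smooth member of $|-K_{X'}|$.

The pullback of $-K_X$ is the sum of $-K_{X'}$ and the exceptional divisor. Away from that divisor, the anti-canonical height on $X'$ is therefore $O(H)$. By induction, some dense open subset of $X$ has $O(B^{1+\varepsilon})$ points of height at most $B$. Lemma \ref{lem:closed} accounts for the rest of $U$. This completes the proofs of Theorem \ref{th:weak}(i) and Theorem \ref{th:main}.

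\section{Surfaces without a smooth anti-canonical curve}
It remains to prove Theorem \ref{th:weak}(ii). The surfaces concerned were classified by Kawakami and Nagaoka \cite{KN}, and the two constructions below are those behind the examples in \cite{BLRT}. Suppose that every member of $|A|$ is singular. Bertini's theorem on the anti-canonical model shows that $d\leq2$.

Let $d=2$. The anti-canonical model has an equation $y^2+a(\mathbf x)y=b(\mathbf x)$, with ternary forms $a$ and $b$ of degrees $2$ and $4$. At a smooth point, the projection to $\PP^2$ has a differential of rank at least $1$. So at most one line has a preimage that is singular at a given smooth ramification point. If the projection were separable, it would follow that a general line has smooth preimage. Hence $p=2$ and $a=0$. Over $K^{1/2}$, the form $b(x_0^2,x_1^2,x_2^2)$ is the square of a form. This defines an injective dominant morphism from $\PP^2$ to the anti-canonical model, under which $A$ pulls back to $\OO(2)$. Every dense open subset of $\PP^2$ has $\gg B^{3/2}$ points of height at most $B^{1/2}$, which gives the result.

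Let $d=1$. A general member of $|A|$ is an integral curve of arithmetic genus $1$ with a single singular point. These points sweep out a curve that is purely inseparable over the base of the pencil, and hence geometrically rational. Over a suitable finite extension $K'$ it has infinitely many rational points. The member that is singular at such a point is rational over $K'$. As it has degree one, it contains $\gg B^2$ points of height at most $B$. Every dense open subset of $X$ meets one of these curves, and the proof is complete.

\end{document}
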